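\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\doct}{\textsc{DOCT}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\any}{any}
\DeclareMathOperator{\both}{both}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\head}{head}
\DeclareMathOperator{\tail}{tail}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\pos}{pos}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Con}{\mathrm{Con}}

\title{The Fixed-Parameter Approximation Threshold of\\
Directed Odd Cycle Transversal is $8/7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

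\begin{document}
\maketitle

\begin{abstract}
We study the directed odd cycle transversal problem, where the input is a digraph and the goal is to delete at most $k$ nodes so that no directed cycle of odd length remains. Lokshtanov, Ramanujan, Saurabh and Zehavi proved that the problem is W[1]-hard and gave a fixed-parameter $2$-approximation. They also ruled out the factor $1+\varepsilon$ for some $\varepsilon>0$ under the Parameterized Inapproximability Hypothesis, and left the best factor open. We show that it is $8/7$. Our main result is a deterministic fixed-parameter $8/7$-approximation. It rests on the principle that parity conflicts are confined to the shadow of a solution, which we apply to one strong component at a time. We complement the algorithm by showing that, under the same hypothesis, no smaller constant factor is possible.
\end{abstract}

\section{Introduction}

In the odd cycle transversal problem, the goal is to delete the fewest nodes from an undirected graph so that it becomes bipartite. In the directed feedback vertex set problem, the goal is to delete the fewest nodes from a digraph so that it becomes acyclic. In this work, we consider their common generalization, \textsc{DirectedOddCycleTransversal} (\doct), which asks for a smallest set of nodes that meets every directed cycle of odd length.

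Both special cases are fixed-parameter tractable (FPT): they can be solved in time $f(k)\cdot n^{O(1)}$, where $k$ is the solution size and $n$ is the input size \cite{RSV04,CLLOR08}. Whether \doct\ is FPT was asked in 2007. Lokshtanov, Ramanujan, Saurabh and Zehavi \cite{LRSZ20} answered this by proving W[1]-hardness, and then turned to approximation. An \emph{FPT $\alpha$-approximation} runs in time $f(k)\cdot n^{O(1)}$ and returns a solution of size at most $\alpha k$ whenever one of size at most $k$ exists. They gave an FPT $2$-approximation. They also introduced the Parameterized Inapproximability Hypothesis (PIH) in order to exclude the factor $1+\varepsilon$ for some unspecified $\varepsilon>0$. They left open whether the factor $2$ can be improved.

\subsection{Our contributions}

We improve the factor to $8/7$ and prove that this is optimal under PIH.

Our starting point is the idea behind the algorithm of Chandrasekaran, Mnich and Mozaffari \cite{CMM} for odd multiway cut in directed acyclic graphs (DAGs). Once a solution is deleted, a node that the terminals reach with both parities cannot have a path to a terminal. So every parity conflict lies in the \emph{shadow} of the solution, and a superset of the shadow can be guessed without knowing the solution. In a DAG, what remains is an undirected odd cycle transversal instance.

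For \doct, we apply this idea to each strong component that the solution leaves, in reverse topological order. Since the problem is W[1]-hard, this cannot succeed for all deleted elements. Our main structural result bounds the number of elements for which it fails by the amount that one saves by enlarging the shadows. We call this amount the \emph{slack}. If the slack is small, we find an almost optimal solution directly. If it is large, one of two greedy procedures does well.

\subsection{Related work}

Shadow removal is due to Marx and Razgon \cite{MR14} and was extended to digraphs by Chitnis et al.\ \cite{CHM13,CCHM15}; a faster version was recently given by Chu et al.\ \cite{Chu26}. The $2$-approximation of \cite{LRSZ20} also uses it to reach an undirected instance, after paying up to $k$ to separate the terminals. The running time of the $2$-approximation was later reduced to $2^{O(k)}n^{O(1)}$ \cite{LMRSZ21}. We know of no earlier improvement of the factor.

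The closest work in technique is the algorithm of Hatzel et al.\ \cite{Hatzel23} for directed multicut with three terminal pairs. They use the flow-augmentation of Kim et al.\ \cite{KKPW} to obtain a constraint satisfaction problem (CSP) with few variables, and use shadow removal to bound its twin-width. We follow this scheme and use their CSP algorithm. In our setting some constraints have no such bound, and the task is to count them. The observation that nested cuts give monotone constraints (Lemma~\ref{lem:cross}) follows the treatment of bundled cuts in \cite{KKPW}. Our greedy procedures have the outline of the algorithm of Chen et al.\ \cite{CLLOR08}. Lemma~\ref{lem:majority} is an algorithmic variant of a theorem of Alon et al.\ \cite{ABKKW06} on majority tournaments.

Our reduction uses path and grid gadgets of the kind introduced by Pilipczuk and Wahlstr\"om \cite{PW18} and adapted to \doct\ in \cite{LRSZ20}. The tight factor comes from arranging them on many levels. The weights of the levels come from a random choice of scale, a device known from the hardness of ordering problems \cite{GHMRC11}.

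\subsection{Results}

Our main result is the following algorithm.

\begin{theorem}\label{thm:alg}
\doct\ has a deterministic FPT $8/7$-approximation.
\end{theorem}

Two remarks explain why the direct approaches do not suffice. In both, the terminals are the nodes of an approximate solution.

\medskip\noindent\textbf{Remark 1.}
One could try to remove the shadow with respect to all terminals at once, as is done for DAGs. However, one terminal may reach the entire strong component of another terminal with both parities. Such nodes are not in the shadow, so the remaining graph need not be bipartite.

\medskip\noindent\textbf{Remark 2.}
One could instead solve the strong components one after another, each optimally. However, an element deleted for one component may also be needed by the components treated later. A different optimal choice loses this benefit, and the element is paid for twice.

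\medskip
We complement Theorem~\ref{thm:alg} with a matching lower bound.

\begin{theorem}\label{thm:hard}
Assuming PIH, \doct\ has no FPT $(8/7-\varepsilon)$-approximation for any $\varepsilon>0$.
\end{theorem}

Both theorems also hold for edge deletion, by the size-preserving reductions in \cite{LRSZ20}. Table~\ref{tab} compares them with the known bounds.

\begin{table}[ht]
\centering
\begin{tabular}{lcc}
\toprule
 & Known & This work\\
\midrule
FPT approximation & $2$ \cite{LRSZ20,LMRSZ21} & $8/7$ (Thm.~\ref{thm:alg})\\
Excluded under PIH & $1+\varepsilon$ for some $\varepsilon>0$ \cite{LRSZ20} & $8/7-\varepsilon$ for all $\varepsilon>0$ (Thm.~\ref{thm:hard})\\
\bottomrule
\end{tabular}
\caption{Fixed-parameter approximability of \doct.}\label{tab}
\end{table}

\noindent\textbf{Organization.}
Section~\ref{sec:prelim} collects notation and tools. We prove Theorem~\ref{thm:alg} in Section~\ref{sec:alg} and Theorem~\ref{thm:hard} in Section~\ref{sec:hard}. Section~\ref{sec:disc} lists open problems. The appendix contains three standard proofs.

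\subsection{Preliminaries}\label{sec:prelim}

We restate the problem to fix the notation.

\medskip\noindent
\fbox{\begin{minipage}{.96\linewidth}
\doct\hfill Parameter: $k$\\[2pt]
\emph{Input:} A digraph $D$ and an integer $k\ge1$.\\
\emph{Task:} Find a set of at most $k$ nodes that meets every odd directed cycle of $D$.
\end{minipage}}
\medskip

Digraphs may have parallel edges. We write $\delta(X)$ for the set of edges leaving a node set $X$. A path is \emph{inside} $X$ if all its nodes are in $X$. The letter $f$ in a bound denotes some computable function.

We say that we can \emph{guess} an object with a given property if, in FPT time, we can compute a list of at most $f(k)(\log n)^{f(k)}$ objects of which at least one has the property. The property may refer to a solution unknown to the algorithm. Since $(\log n)^{c}\le f(c)\cdot n$, we can explore all outcomes of $f(k)$ successive guesses in FPT time.

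\paragraph{Double covers.}
In a \emph{signed digraph} $G$, each edge $e$ has a parity $\pi(e)\in\Z_2$, and the parity of a walk is the sum over its edges. The \emph{double cover} $\wt G$ has node set $V(G)\times\Z_2$. Each edge $e=uv$ has two \emph{copies} $e^0,e^1$, where $e^\sigma$ goes from $(u,\sigma)$ to $(v,\sigma+\pi(e))$. Thus odd closed walks through $v$ correspond to walks from $(v,0)$ to $(v,1)$. For $X\subseteq V(G)$, let $\wt X:=X\times\Z_2$. For $\Lambda\subseteq V(\wt G)$, let $\any(\Lambda)$ and $\both(\Lambda)$ be the sets of nodes of $G$ with at least one copy and with both copies in $\Lambda$, respectively. Every edge leaving $\any(\Lambda)$ or $\both(\Lambda)$ has a copy in $\delta(\Lambda)$.

\paragraph{Closed sets and shadows.}
Let $H$ be a digraph with a set $T$ of sinks. The (reverse) \emph{shadow} of an edge set is the set of nodes that cannot reach $T$ after its deletion. For $X\subseteq V(H)\setminus T$, let
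\[
\rho(X):=\min\{|\delta(W)| : X\subseteq W\subseteq V(H)\setminus T\}.
\]
By submodularity there is a unique largest minimizer, which we denote by $\cl(X)$. Sets of this form are \emph{closed}. Every proper superset of a closed set $W$ that avoids $T$ has more leaving edges than $W$. Hence, for closed $W$ and $Y\subseteq V(H)\setminus T$,
\begin{equation}\label{eq:absorb}
\text{if every edge of $\delta(Y)$ has an end in $W$, then $Y\subseteq W$,}
\end{equation}
because in that case $\delta(W\cup Y)\subseteq\delta(W)$. In particular, $W$ is the shadow of $\delta(W)$.

We need a form of shadow covering \cite{MR14,CHM13} and the anti-isolation lemma (see \cite{PW18}). Both are proved in the appendix.

\begin{proposition}\label{prop:shadow}
Given $H$, $T$ and $k$, for any closed set $W$ with $|\delta(W)|\le k$ and any set $Q$ of at most $k$ nodes outside $W$, we can guess a set $Z$ with $W\subseteq Z$ and $Z\cap Q=\emptyset$.
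\end{proposition}

\begin{proposition}\label{prop:anti}
Let $z,v_1,\dots,v_M$ be nodes and $Y_1,\dots,Y_M$ node sets of a digraph. Suppose that for each $i$ we have $|\delta(Y_i)|\le h$, there is a $z\to v_i$ path inside $Y_i$, and $v_{i'}\notin Y_i$ for all $i'\ne i$. Then $M\le(h+1)4^{h+1}$.
\end{proposition}

\paragraph{Frames.}
Let $\Sigma$ and $\Theta$ be disjoint node sets in a digraph $H$ with unit capacities. Add a source $s^*$ with edges to $\Sigma$, a sink $t^*$ with edges from $\Theta$, and possibly further edges, giving all new edges infinite capacity. A \emph{frame} for $(H,\Sigma,\Theta)$ is such a network together with a maximum flow consisting of paths $P_1,\dots,P_\lambda$, where $\lambda\le2k$.

A \emph{side} of the frame is a set $X\subseteq V(H)$ such that the edges leaving $X\cup\{s^*\}$ have total capacity $\lambda$. A side contains $\Sigma$ and avoids $\Theta$, and a union of sides is a side. The set $\delta(X)$ consists of one edge $X[i]$ from each path $P_i$. The inner nodes of $P_i$ before this edge are in $X$, and those after it are not. We order the edges of each path from $s^*$ to $t^*$.

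A \emph{region} is a set $\Lambda$ with $\Sigma\subseteq\Lambda\subseteq V(H)\setminus\Theta$ in which every node is reachable from $\Sigma$ inside $\Lambda$. A frame \emph{fits} $\Lambda$ if it has a side $X\supseteq\Lambda$ such that
\begin{enumerate}
\item[(F1)] every node of $X$ that lies on some $P_i$ is in $\Lambda$, and
\item[(F2)] every edge of $\delta(\Lambda)$ whose head has a path to $\Theta$ in $H-\Lambda$ is one of the edges $X[i]$.
\end{enumerate}
In that case we write $\Lambda[i]:=X[i]$. By (F1), this edge is in $\delta(\Lambda)$.

\begin{proposition}[Flow-augmentation {\cite[Thm.~3.2]{KKPW}}]\label{prop:flow}
Given $(H,\Sigma,\Theta)$ and $k$, for any region $\Lambda$ with $|\delta(\Lambda)|\le2k$, we can guess a frame that fits $\Lambda$.
\end{proposition}

In the terminology of \cite{KKPW}, $\delta(\Lambda)$ is a star cut. Their deterministic algorithm lists $2^{O(k^4\log k)}(\log n)^{O(k^3)}$ augmented networks with maximum flows. In one of them, no added edge leaves $\Lambda\cup\{s^*\}$, the edges of $\delta(\Lambda)$ whose heads reach $t^*$ without using $\delta(\Lambda)$ form a minimum cut, and the flow uses no other edge of $\delta(\Lambda)$. We take $X$ to be the set of nodes of $H$ reachable from $s^*$ after deleting that minimum cut.

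\paragraph{Links.}
Consider frames in double covers of $G$ or of its subgraphs. A \emph{link} consists of two different paths $P,P'$, from the same frame or from different frames, and two bits $\sigma,\sigma'$. Its \emph{candidates} are the edges $g$ of $G$ with $g^\sigma$ on $P$ and $g^{\sigma'}$ on $P'$. For candidates of the same link, we write $g\prec g'$ if $g$ comes strictly earlier on both paths. A set $A$ of candidates is \emph{$w$-narrow} if, for every $g\in A$, the set $\{a\in A: g\prec a\}$ has no antichain of size $w+1$. A choice of sides \emph{obeys} $A$ if it cuts $P$ at $g^\sigma$ and $P'$ at $g^{\sigma'}$ for one and the same $g\in A$.

\begin{proposition}[After Hatzel et al.\ \cite{Hatzel23}]\label{prop:csp}
Suppose we are given frames with $m$ paths in total, a set of permitted edges on each path, and at most one link with a $w$-narrow set for each pair of paths. In time $f(m,w)\cdot n^{O(1)}$, we can find one side of each frame so that only permitted edges are cut and all the given sets are obeyed, or determine that this is impossible.
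\end{proposition}

\begin{proof}
A $0$-$1$ matrix has an \emph{$\ell$-grid minor} if its rows and its columns can each be split into $\ell$ intervals so that all $\ell^2$ cells contain a $1$. Consider CSPs over totally ordered domains in which each constraint binds two variables, and is either closed under decreasing both values or a partial bijection whose matrix has no $\ell$-grid minor. By \cite[Sec.~3]{Hatzel23}, these are solved by a deterministic algorithm that is FPT in $\ell$ and the numbers of variables and constraints.

Take a variable $x_i$ for each path, ranging over its permitted edges. The source sides of minimum cuts are the sets that contain $s^*$, avoid $t^*$ and have no leaving residual edge. Flow paths can be traversed backwards in the residual network. Hence $x_1,\dots,x_\lambda$ are the cut edges of a side of their frame if and only if there is no residual path from $\tail(x_i)$ to $\head(x_{i'})$ for any $i,i'$. For $i=i'$ this restricts a domain. For $i\ne i'$ it is preserved when $x_i$ moves earlier and $x_{i'}$ moves later. It becomes a constraint of the first kind once we add a copy of $x_{i'}$ with the reversed order, tied to $x_{i'}$ by the identity. That bijection has no $2$-grid minor.

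A $w$-narrow set gives a partial bijection with no $(w+2)$-grid minor. Indeed, an entry in the first cell would precede an antichain taken from the anti-diagonal of the last $(w+1)\times(w+1)$ cells. So the cited algorithm applies, and we find a solution by fixing the variables one at a time.
\end{proof}

\section{An FPT $8/7$-approximation for \doct}\label{sec:alg}

We first reduce to instances with ordered terminals. We then describe three procedures, and show that the best of their outputs has size at most $8k/7$.

\subsection{Ordered instances}

An \emph{ordered instance} is a signed digraph $G$ with distinct terminals $t_1,\dots,t_r$, where $r\le2k$. An edge set is \emph{feasible} if it meets every odd closed walk through a terminal. A feasible set $S$ is \emph{ordered} if $|S|\le k$, the graph $G-S$ has no $t_j\to t_i$ path with $i<j$, and the tail of every edge of $S$ has out-degree one in $G$. The following reduction is standard and is proved in the appendix.

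\begin{lemma}\label{lem:ordered}
If $(D,k)$ has a solution, then we can guess an ordered instance that has an ordered set. Any feasible set of size at most $2k$ yields, in polynomial time, a directed odd cycle transversal of $D$ that is no larger.
\end{lemma}

Fix an ordered instance and, for the analysis, an ordered set $S$. For each \emph{level} $j\in\{1,\dots,r\}$, let $T_j:=\{t_1,\dots,t_j\}$ and
\[
\Sigma_j:=\{(t_j,0)\}\cup\big(\{t_{j+1},\dots,t_r\}\times\Z_2\big),\qquad
\Theta_j:=\{(t_j,1)\}\cup\big(\{t_1,\dots,t_{j-1}\}\times\Z_2\big).
\]
Let $\Lambda_j$ be the set of nodes reachable from $\Sigma_j$ in the double cover of $G-S$. Since $S$ is ordered, $\Lambda_j$ is a region for $(\wt G,\Sigma_j,\Theta_j)$, and $|\delta(\Lambda_j)|\le2k$. Define
\[
R_j:=\any(\Lambda_j),\qquad U_j:=\both(\Lambda_j),\qquad R_{r+1}:=\emptyset .
\]
The set $R_j$ consists of the nodes reachable from $t_j,\dots,t_r$ in $G-S$. Hence $R_{j+1}\subseteq U_j\subseteq R_j$. Moreover, $U_j\cap T_j=\emptyset$ and $\delta(U_j)\subseteq S$. So the set $U_j$ of parity conflicts lies in the shadow of $S$ with respect to $T_j$, as in \cite{CMM}.

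We distinguish two kinds of solution edges at level $j$:
\[
B_j:=\{e\in\delta(U_j):\tail(e)\notin R_{j+1}\},\qquad
C_j:=\{e\in S:\tail(e)\in R_j\setminus U_j\}.
\]
These $2r$ subsets of $S$ are pairwise disjoint. With $b:=\sum_j|B_j|$ and $c:=\sum_j|C_j|$, we therefore have $b+c\le k$. We also have $|\delta(U_j)|+|C_j|\le k$.

For $F\subseteq V(G)\setminus T_j$, let $\rho_j^F(X)$ denote the value $\rho(X\setminus F)$ in the digraph $G-F$ with sink set $T_j$. The \emph{slack} of $F$ at level $j$ is
\begin{equation}\label{eq:slack}
s_j(F):=|B_j|+\rho_j^F(R_{j+1})-\rho_j^F(U_j).
\end{equation}
It compares two ways of cutting $U_j$ from $T_j$ in $G-F$. The first uses $B_j$ together with a minimum cut for $R_{j+1}$. The second uses a minimum cut for $U_j$.

\subsection{Sweeps}

A \emph{sweep} starts with $F_{r+1}:=\emptyset$ and treats the levels $j=r,\dots,1$ in turn. At level $j$ it chooses a set $X_j$ in the double cover of $G-F_{j+1}$ that contains $(t_j,0)$, avoids $\Theta_j$ and has $|\delta(X_j)|\le2k$ in that cover. It \emph{deletes} the edges that have a copy in $\delta(X_j)$, and sets $F_j:=F_{j+1}\cup\any(X_j)$. Thus $F_{j+1}$ contains $t_{j+1},\dots,t_r$ and avoids $T_j$. The slack of a sweep $\F$ is $s(\F):=\sum_js_j(F_{j+1})$.

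\begin{lemma}\label{lem:sweep}
The edges deleted by a sweep form a feasible set, and $|\delta_G(F_j)|\le2kr$ for every $j$.
\end{lemma}

\begin{proof}
An edge leaving $F_j$ either leaves $F_{j+1}$, or leaves $\any(X_j)$ in $G-F_{j+1}$. By induction it is deleted, which gives the bound. So an odd closed walk through $t_j$ that uses no deleted edge never enters $F_{j+1}$. It lifts to a walk from $(t_j,0)$ to $(t_j,1)$ in the double cover of $G-F_{j+1}$. This walk uses an edge of $\delta(X_j)$, a contradiction.
\end{proof}

The following lemmas describe our three procedures. Slack helps the first two and hurts the third.

\begin{lemma}\label{lem:first}
We can guess a sweep $\F$ that deletes at most $2b+c-2s(\F)$ edges.
\end{lemma}

\begin{lemma}\label{lem:second}
We can guess a sweep $\F$ that deletes at most $b+\frac32c-s(\F)$ edges.
\end{lemma}

\begin{lemma}\label{lem:third}
Given any sweep $\F$, we can guess a feasible set of size at most $k+s(\F)$.
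\end{lemma}

We postpone their proofs and first derive the main theorem.

\begin{algorithm}[ht]
\caption{An $8/7$-approximation for \doct}\label{alg:main}
\begin{algorithmic}[1]
\State \textbf{Input:} A digraph $D$ and an integer $k$.
\State Guess an ordered instance by Lemma~\ref{lem:ordered}.
\State Guess a sweep $\F_1$ by Lemma~\ref{lem:first}, and let $S_1$ be its set of deleted edges.
\State Guess a sweep $\F_2$ by Lemma~\ref{lem:second}, and let $S_2$ be its set of deleted edges.
\State Guess which sweep has smaller slack, and apply Lemma~\ref{lem:third} to it to obtain $S_3$.
\If{in some branch, some $S_i$ is feasible and $|S_i|\le 8k/7$}
\State \Return the corresponding directed odd cycle transversal of $D$
\EndIf
\State \Return ``no solution of size at most $k$''
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
We use Algorithm~\ref{alg:main}. Feasibility can be tested by reachability in $\wt G$, so the algorithm runs in FPT time and every set it returns is valid. Suppose that $(D,k)$ has a solution, and consider the branch in which all guesses are correct. Let $s:=\min\{s(\F_1),s(\F_2)\}$. Then
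\[
|S_1|+2|S_2|+4|S_3|\le(2b+c-2s)+(2b+3c-2s)+(4k+4s)=4(b+c)+4k\le8k .
\]
Hence one of the three feasible sets has size at most $8k/7$.
\end{proof}

\subsection{Instances with large slack}

The two sweeps begin each level $j$ in the same way. Let $F:=F_{j+1}$ and $H:=G-F$. In $H$, with sink set $T_j$, let $W:=\cl(U_j\setminus F)$, so that $|\delta(W)|=\rho_j^F(U_j)\le|\delta_G(U_j)|$. Let $\Sigma$ consist of $(t_j,0)$ and those nodes of $\Lambda_j$ that are copies of heads of edges in $\delta_G(F)$. Let $\Gamma$ be the set of nodes of $\wt H$ reachable from $\Sigma$ inside $(\Lambda_j\setminus\wt F)\cup\wt W$. Then $\Gamma$ is a region for $(\wt H,\Sigma,\Theta_j)$. It describes the solution at level $j$ after its shadow has been enlarged to $W$.

\begin{lemma}\label{lem:gamma}
We have $R_j\setminus F\subseteq\any(\Gamma)$ and $\both(\Gamma)\subseteq W$. Every edge $e$ of $H$ with a copy in $\delta(\Gamma)$ is of one of two types:
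\begin{enumerate}
\item[(i)] $e\in\delta(W)$, and both copies of $\tail(e)$ are in $\Gamma$;
\item[(ii)] $e\in C_j$, and exactly one copy of $\tail(e)$ is in $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a node of $\Lambda_j\setminus\wt F$ and a path to it from $\Sigma_j$ inside $\Lambda_j$. If the path avoids $\wt F$, then it starts at $(t_j,0)$. Otherwise its part after the last node in $\wt F$ starts in $\Sigma$. Thus $\Lambda_j\setminus\wt F\subseteq\Gamma$, which gives the first inclusion. A node of $\both(\Gamma)\setminus W$ would have both copies in $\Lambda_j$, and so would lie in $U_j\setminus F\subseteq W$. This gives the second inclusion.

The head of an edge of $\delta(\Gamma)$ is outside $\Lambda_j\cup\wt W$. If $\tail(e)\in W$, then $e\in\delta(W)$. In this case $\tail(e)$ is reachable from $U_j\setminus F$ inside $W$, since otherwise the set of nodes so reachable would have fewer leaving edges than $W$. Both lifts of such a path lie in $\Gamma$, so $e$ has type (i). If $\tail(e)\notin W$, then the copy of $e$ leaves $\Lambda_j$. Hence $e\in S$ and $\tail(e)\in R_j\setminus U_j$, so $e$ has type (ii).
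\end{proof}

By Lemma~\ref{lem:gamma},
\begin{equation}\label{eq:gamma}
|\delta(\Gamma)|\le2\rho_j^F(U_j)+|C_j|\le2k .
\end{equation}
By Lemma~\ref{lem:sweep}, there are at most $4^{2kr}$ possibilities for $\Sigma$. We guess $\Sigma$, and then use Proposition~\ref{prop:flow} to guess a frame that fits $\Gamma$. Every side of this frame is a valid choice of $X_j$. The two sweeps differ only in which side they choose.

\begin{proof}[Proof of Lemma~\ref{lem:first}]
Let $X_j$ be the largest side. It contains $\Gamma$, so $R_j\subseteq F_j$ by Lemma~\ref{lem:gamma}. Therefore the term $\rho_j^F(R_{j+1})$ in \eqref{eq:slack} is zero at every level. By \eqref{eq:gamma}, level $j$ deletes at most $2(|B_j|-s_j(F))+|C_j|$ edges. We sum over $j$.
\end{proof}

The first sweep may pay twice for an edge of type (i), once for each copy. The second sweep will pay only once. In exchange it cannot move past all edges of type (ii), but the next lemma lets it move past half of them.

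\begin{lemma}\label{lem:majority}
Let $\mathcal Y\subseteq\{1,\dots,N\}^m$ be non-empty, where $m\ge1$ and $N\ge2$. Suppose an oracle, given a vector $a$, returns some $x\in\mathcal Y$ with $x\ge a$ or reports that there is none. With $f(m)\log N$ oracle calls and $f(m)N^{O(1)}$ further time, we can compute a list of $O(m^2\log N)$ members of $\mathcal Y$ with the following property: for every $y\in\mathcal Y$, some $x$ in the list has $x_i\ge y_i$ for at least $m/2$ indices $i$.
\end{lemma}

\begin{proof}
We use the multiplicative weights algorithm \cite{AHK12}. In each of $\tau$ rounds, it announces a distribution on $\{1,\dots,N\}$ and is then given a gain in $[-1,1]$ for each value. Its total expected gain is at least that of any fixed value minus $O(\sqrt{\tau\log N})$. We run one copy for each coordinate.

Let $p_1,\dots,p_m$ be the distributions in some round. Define
\[
\phi_i(a):=\E_{a'\sim p_i}\sgn(a-a'),\qquad \phi(x):=\sum_i\phi_i(x_i).
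\]
Each $\phi_i$ is non-decreasing, and has mean zero under $p_i$. Rounded down to a multiple of $1/(3m)$, it takes at most $6m+1$ values. For each of these values record the least argument attaining it, and call the oracle on every vector of recorded arguments. The answer $x$ with the largest $\phi(x)$ satisfies $\phi(x)\ge\phi(y)-1/3$ for all $y\in\mathcal Y$.

If $\phi(x)\ge-2/3$, we add $x$ to the list and give value $a$ in coordinate $i$ the gain $\sgn(a-x_i)$. Otherwise we give it the gain $-\phi_i(a)$.

Suppose that the final list fails for $y\in\mathcal Y$. In a round of the first kind, $y_i>x_i$ holds for more than $m/2$ indices. So $y$ gains at least $1$, while the algorithms together gain $-\phi(x)\le2/3$. In a round of the second kind, $y$ gains $-\phi(y)>1/3$, while the algorithms gain $0$. Hence $\tau/3\le O(m\sqrt{\tau\log N})$, which is false for a suitable $\tau=O(m^2\log N)$.
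\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:second}]
At level $j$, we guess the set $I$ of indices $i$ for which $\Gamma[i]$ is a copy of an edge of type (ii). Thus $|I|\le|C_j|$. We also guess the pairs $(i,i')$ with $\Gamma[i]=e^0$ and $\Gamma[i']=e^1$ for some edge $e$, which must have type (i). Each such pair defines a link with candidate $e$. By Proposition~\ref{prop:shadow}, we guess a set $Z\supseteq W$ that contains no head of an edge of $\delta(W)$.

For each link, take the candidates with head outside $Z$, and let $A$ be the set of minimal ones among them. This set is an antichain, so it is $0$-narrow. It contains $e$. Indeed, $\head(e)\notin Z$, and every $g\prec e$ has $\head(g)\in\both(\Gamma)\subseteq Z$ by (F1) and Lemma~\ref{lem:gamma}.

Let $\mathcal Y$ be the set of vectors $(X[i])_{i\in I}$, over all sides $X$ that obey these antichains. It contains $(\Gamma[i])_{i\in I}$, and Proposition~\ref{prop:csp} provides the oracle for Lemma~\ref{lem:majority}. So we can guess a side $X_j$ that obeys the antichains and has $X_j[i]<\Gamma[i]$ for at most $|I|/2$ indices $i\in I$. (If $I$ is empty, any side obeying the antichains will do.)

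The two paths of a link give only one deleted edge. So the number of edges deleted at level $j$ is at most the number of edges with a copy in $\delta(\Gamma)$, which is at most
\begin{equation}\label{eq:second}
\rho_j^F(U_j)+|C_j|=|B_j|+|C_j|-s_j(F)+\rho_j^F(R_{j+1}).
\end{equation}
The last term is zero for $j=r$. The following claim bounds it at the other levels.

\begin{claim}\label{cl:half}
For $j\ge2$, we have $\rho_{j-1}^{F_j}(R_j)\le|C_j|/2$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:half}]
Consider a path from $R_j\setminus F_j$ to $T_{j-1}$ in $G-F_j$. It starts in $\any(\Gamma)$ and ends outside it. Let $e$ be the edge following its last node in $\any(\Gamma)$. By (F2), every copy of $e$ whose tail is in $\Gamma$ is one of the edges $\Gamma[i]$. For every such $i$ we have $X_j[i]<\Gamma[i]$, because $\tail(e)\notin F_j$.

If $e$ has type (i), this holds on both paths of its link. Then the candidate cut by $X_j$ precedes $e$, although both belong to the same antichain. So $e$ has type (ii), and it is one of at most $|I|/2$ edges that do not depend on the path. These edges separate $R_j\setminus F_j$ from $T_{j-1}$ in $G-F_j$.
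\end{proof}

Summing \eqref{eq:second} over all levels gives at most $b+c-s(\F)+c/2$ deleted edges.
\end{proof}

\subsection{Instances with small slack}

The third procedure treats all levels together. For each $j$, we guess a frame for $(\wt G,\Sigma_j,\Theta_j)$ that fits $\Lambda_j$. Each edge $\Lambda_j[i]$ is a copy of an edge of $S$, which we call the \emph{owner} of the path. We guess which paths have the same owner, and which copy of the owner each path uses. Any two paths with the same owner $e$ then define a link, and $e$ is one of its candidates. If the two paths are in the same frame, they use different copies of $e$, because flow paths share no edge of $\wt G$.

We say that a link is \emph{settled} once we have guessed a $w$-narrow set of candidates that contains its owner, where $w$ depends only on $k$. The sets below are narrow by construction, whether or not the guesses are correct. Our aim is to settle all but at most $s(\F)$ links.

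\begin{lemma}\label{lem:cross}
Every link between paths of different levels can be settled.
\end{lemma}

\begin{proof}
Let $P$ be at level $j$ and $P'$ at level $i<j$. Let $A$ be the set of candidates $a$ such that no candidate is earlier than $a$ on $P$ and later than $a$ on $P'$. Then $A$ is a chain, so it is $1$-narrow. If $g$ is earlier than the owner on $P$, then $\head(g)\in R_j\subseteq U_i$ by (F1). So both copies of $\head(g)$ are in $\Lambda_i$, and $g$ is not later than the owner on $P'$. Hence the owner is in $A$.
\end{proof}

Now fix a level $j$, and consider only the at most $k$ links with both paths at this level. A candidate $a$ is \emph{tight} if both of its copies leave some side. For tight $a$, let $X$ be the largest such side and put $U(a):=\both(X)$. This set can be computed by a minimum cut computation, and $|\delta(U(a))|\le2k$. We will use three properties.
\begin{enumerate}
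\item[(P1)] The owner $e$ of a link is tight, and $U_j\subseteq U(e)$.
\item[(P2)] If $a'\neq a$ is a candidate of the same link that is incomparable with $a$, then $\tail(a')\notin U(a)$.
\item[(P3)] If $g\prec e$ are candidates of any link and $\tail(e)\in U(a)$, then $\head(g)\in U(a)$.
\end{enumerate}
Property (P1) holds because the frame fits $\Lambda_j$. The other two hold because a side meets every flow path in an initial segment.

For a node $z$, write $z\leadsto a$ if $a$ is tight and there is a path from $z$ to $\tail(a)$ inside $U(a)$. For candidates $e$ and $a$, possibly of different links, write $e\to a$ if $a$ is tight, $\tail(e)\in U(a)$, and $\head(g)\leadsto a$ for some $g\prec e$. Define
\[
N(z):=\{a: z\leadsto a_0\to a_1\to\dots\to a_q=a\ \text{ for some }0\le q\le k\text{ and candidates }a_0,\dots,a_q\}.
\]
These sets can be computed in polynomial time.

\begin{lemma}\label{lem:chains}
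There is a number $w$, computable from $k$, such that every set $N(z)$ is a union of at most $w$ chains.
\end{lemma}

\begin{proof}
Let $\alpha:=(2k+1)4^{2k+1}$. By (P2) and Proposition~\ref{prop:anti}, for any node $z$, the candidates $a$ of one link with $z\leadsto a$ contain no antichain of size larger than $\alpha$. By Dilworth's theorem, $\{a:z\leadsto a\}$ is a union of $k\alpha$ chains.

Next, fix a chain $\mathcal C$. Let $a_1,\dots,a_M$ be an antichain in one link such that $e_i\to a_i$ for some $e_i\in\mathcal C$. Choose the indices so that $e_M$ is last in $\mathcal C$ among the $e_i$. For each $i$, there are a candidate $g_i\prec e_i$ and a path $Q_i$ from $\head(g_i)$ to $\tail(a_i)$ inside $U(a_i)$. Since $g_i\prec e_M$, the path $Q_i$ starts in $U(a_M)$ by (P3). For $i<M$, it ends outside $U(a_M)$ by (P2), so it uses one of the at most $2k$ edges leaving $U(a_M)$. If $z'$ is the head of such an edge, then $z'\leadsto a_i$ for every $Q_i$ that uses the edge. So at most $\alpha$ of the paths use it, and $M\le2k\alpha+1$.

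Thus the candidates reached from a chain by one step $\to$ form a union of $k(2k\alpha+1)$ chains. We may take $w:=k\alpha\sum_{q=0}^k\big(k(2k\alpha+1)\big)^q$.
\end{proof}

Both copies of the owner $e$ of a link leave $\Lambda_j$, so $e\in\delta(U_j)$. Suppose first that $\tail(e)\in R_{j+1}$. Then some terminal $t$ has a path to $\tail(e)$ inside $R_{j+1}\subseteq U_j$, and $e\in N(t)$ by (P1). We guess $t$ and settle the link with its candidates in $N(t)$. The remaining owners belong to $B_j$. They are handled by the following lemma, which is the main step of the algorithm.

\begin{lemma}\label{lem:settle}
Given $F\subseteq V(G)\setminus T_j$, we can settle all but at most $s_j(F)$ of the links at level $j$ whose owners are in $B_j$.
\end{lemma}

\begin{proof}
We settle the links one at a time, and guess when to stop. We work in $H:=G-F$ with sink set $T_j$. Let $J$ be the set of edges of $B_j$ that currently own no unsettled link at level $j$. Define
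\[
W:=\cl\big((R_{j+1}\cup\{\tail(e):e\in J\})\setminus F\big),\qquad
K:=\{e\in B_j\cap E(H):\tail(e)\notin W\}.
\]
The sets $J$, $W$ and $K$ are used only in the analysis. Since $K\cap J=\emptyset$, each edge of $K$ owns an unsettled link. Since $W$ is the closure of a subset of $U_j$, we have $|\delta(W)|\le k$. Since tails of edges of $S$ have out-degree one, we also have
\begin{equation}\label{eq:W}
|\delta(W)|\le\rho_j^F(R_{j+1})+|J|.
\end{equation}

\begin{claim}\label{cl:reach}
Every node $z\in U_j\setminus(F\cup W)$ has a path inside $U_j$ to the tail of an edge of $K$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:reach}]
Let $Y$ be the set of nodes reachable from $z$ inside $U_j\setminus F$. An edge of $H$ that leaves $Y$ also leaves $U_j$. So its tail is in $R_{j+1}\setminus F\subseteq W$, or the edge is in $B_j$. If no such edge is in $K$, then all of them have their tails in $W$. Then $Y\subseteq W$ by \eqref{eq:absorb}, contradicting $z\notin W$.
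\end{proof}

If $K=\emptyset$, then $U_j\setminus F\subseteq W$ by Claim~\ref{cl:reach}. Hence $\rho_j^F(U_j)\le|\delta(W)|$. By \eqref{eq:slack} and \eqref{eq:W}, we get $|B_j\setminus J|\le s_j(F)$, and we stop.

Suppose that $K\ne\emptyset$. We show how to settle one more link. No edge of $K$ has its head in $W$, since otherwise \eqref{eq:absorb} would put its tail, which has out-degree one, in $W$. By Proposition~\ref{prop:shadow}, we guess a set $Z\supseteq W$ that contains no head of an edge of $K$. Call a candidate \emph{live} if its head is outside $F\cup Z$. All edges of $K$ are live.

\begin{claim}\label{cl:sink}
There is an edge $e\in K$ such that $e\in N(\head(g))$ for every live $g\prec e$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:sink}]
Define an auxiliary digraph on $K$. It has an arc from $e$ to $e'$ if, for some live $g\prec e$, there is a path from $\head(g)$ to $\tail(e')$ inside $U_j$. By (P1), this implies $\head(g)\leadsto e'$ and $e\to e'$. Choose $e$ in a strong component of the auxiliary digraph that no arc leaves.

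Let $g\prec e$ be live. By (F1), $\head(g)\in U_j\setminus(F\cup W)$. By Claim~\ref{cl:reach}, $\head(g)$ has a path inside $U_j$ to the tail of some $e'\in K$. So $\head(g)\leadsto e'$, and there is an arc from $e$ to $e'$. By the choice of $e$, the auxiliary digraph has a path from $e'$ to $e$, and this path has fewer than $k$ arcs. Hence $e\in N(\head(g))$.
\end{proof}

We guess the link owned by this edge $e$. Let $A$ be the set of its live candidates $a$ such that $a\in N(\head(g))$ for every live $g\prec a$. Then $e\in A$. For each $g\in A$, the members of $A$ that follow $g$ all lie in $N(\head(g))$. By Lemma~\ref{lem:chains}, $A$ is $w$-narrow, so the link is settled. This step is repeated at most $k$ times.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:third}]
We settle links as above, using $F=F_{j+1}$ in Lemma~\ref{lem:settle} at level $j$. At most $s(\F)$ links remain unsettled. The sides that cut the edges $\Lambda_j[i]$ obey the narrow sets of all settled links. So Proposition~\ref{prop:csp} finds sides $X_1,\dots,X_r$ that obey them as well. We return the edges that have a copy in some $\delta(X_j)$. This set is feasible, because $X_j$ separates $(t_j,0)$ from $(t_j,1)$ in $\wt G$.

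To bound its size, group the paths by owner. There are at most $k$ groups. An owner lies in at most one set $B_j$ and owns at most one link within level $j$, so each group has at most one unsettled link. A group with no unsettled link contributes one edge to the output, and any other group contributes at most two. The total is at most $k+s(\F)$.
\end{proof}

\section{Hardness of approximation}\label{sec:hard}

In this section we prove Theorem~\ref{thm:hard}. A \emph{binary CSP} consists of a graph whose nodes are variables with domain $[n]:=\{1,\dots,n\}$, and a set of allowed pairs of values for each edge. The parameter is the number of variables. We use PIH in the following form \cite{LRSZ20}: for some $\eta>0$, no FPT algorithm distinguishes satisfiable instances from those in which every assignment violates at least an $\eta$ fraction of the edges.

\begin{proposition}\label{prop:pih}
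Assume PIH and let $\gamma>0$. No FPT algorithm distinguishes satisfiable bipartite binary CSPs from those in which every assignment satisfies at most a $\gamma$ fraction of the edges.
\end{proposition}

This is the usual consequence of parallel repetition. The edge--variable game of a negative instance is a projection game of value at most $1-\eta/2$. By Rao's theorem \cite{Rao11}, a number of repetitions that depends only on $\eta$ and $\gamma$, and not on the domain, lowers the value to $\gamma$.

Fix an integer $M\ge2$. We start from an instance of Proposition~\ref{prop:pih} with $\gamma=1/M$ and no isolated variables, and write $\Delta:=\sum_x\deg(x)$. We will build a signed digraph in which each node either has a positive weight or is \emph{protected}. A \emph{transversal} is a set of unprotected nodes that meets every odd closed walk.

\subsection{Construction}

\paragraph{Levels.}
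Let $q:=4M^4$. The levels are the words in $[M]^q$, numbered $1,2,\dots$ in lexicographic order. Define a random \emph{sample} $j_1<\dots<j_M$ of levels as follows. Choose $\ell\in\{0,\dots,q-1\}$ and then a prefix $\omega\in[M]^\ell$ uniformly. Independently for each $\alpha\in[M]$, let $j_\alpha$ be a uniformly random level with prefix $\omega\alpha$. Let $p_j$ be the probability that $j$ is in the sample. For $i<j$, let $p_{ij}$ be the probability that $i$ and $j$ are consecutive in it. Thus $\sum p_j=M$ and $\sum p_{ij}=M-1$.

Each level $j$ has two protected nodes $t_j^0,t_j^1$, joined by an odd edge in each direction. All other edges will be even.

\paragraph{Tracks.}
A \emph{track} consists of protected nodes with indices $0,\dots,n$ and unprotected \emph{gates} $1,\dots,n$, where gate $a$ lies between nodes $a-1$ and $a$. Its edges run in increasing order, in decreasing order, or both ways. For each variable $x$ we add the following tracks.
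\begin{itemize}
\item For each level $j$, the \emph{selector} $\Sel_j(x)$ is a two-way track with nodes $w^j_0,\dots,w^j_n$. We join $w^j_0$ to $t_j^0$ and $w^j_n$ to $t_j^1$, in both directions. The gates have weight $2p_j\deg(x)$.
\item For each pair $i<j$ with $p_{ij}>0$, there are two \emph{connectors}, each with its own nodes $c_0,\dots,c_n$. The connector $\Con^+_{ij}(x)$ is increasing and has edges $t_j^0\to c_0$ and $c_n\to t_i^1$. The connector $\Con^-_{ij}(x)$ is decreasing and has edges $t_j^1\to c_n$ and $c_0\to t_i^0$. Both have edges $w^i_a\to c_a\to w^j_a$ for $0\le a\le n$. The gates have weight $2p_{ij}\deg(x)$.
\end{itemize}
We call $\Con^\pm_{ij}(x)$ an \emph{upper} connector of level $i$ and a \emph{lower} connector of level $j$.

\paragraph{Grids.}
For each level $j$ and each of the $\Delta$ ordered pairs $(x,y)$ of adjacent variables, we add a grid with nodes $g_{a,b}$ for $a,b\in[n]$. It has edges $g_{a,b}\to g_{a,b+1}$ along the rows and $g_{a,b}\to g_{a-1,b}$ along the columns. The node $g_{a,b}$ has weight $p_j$ if $(a,b)$ is allowed for $(x,y)$, and is protected otherwise. For all $a,b\in[n]$, we attach the grid to the connectors of level $j$ by the edges
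\begin{align*}
c_{a-1}&\to g_{a,1} &&\text{for each lower $+$ connector of $x$,}\\
g_{a,n}&\to c_a &&\text{for each upper $+$ connector of $x$,}\\
c_b&\to g_{n,b} &&\text{for each lower $-$ connector of $y$,}\\
g_{1,b}&\to c_{b-1} &&\text{for each upper $-$ connector of $y$.}
\end{align*}

\subsection{Satisfiable instances}

\begin{lemma}\label{lem:yes}
If the CSP is satisfiable, then there is a transversal of weight at most $7M\Delta$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a satisfying assignment. Delete gate $\varphi(x)$ from every track of $x$, and $g_{\varphi(x),\varphi(y)}$ from every grid of $(x,y)$. The total weight is $(2M+4(M-1)+M)\Delta\le7M\Delta$.

We label the remaining nodes. The labels are the pairs $(j,0)$ and $(j,1)$, of \emph{height} $j$, and the half-integers $j\pm\frac12$, which are their own heights. Call an edge \emph{monotone} if it preserves the label or strictly increases the height. Give $t_j^\sigma$ the label $(j,\sigma)$. Label the two parts of each track of $x$, including their gates, as follows.
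\begin{center}
\begin{tabular}{lccc}
\toprule
 & $\Sel_j(x)$ & $\Con^+_{ij}(x)$ & $\Con^-_{ij}(x)$\\
\midrule
indices $<\varphi(x)$ & $(j,0)$ & $(j,0)$ & $(i,0)$\\
indices $\ge\varphi(x)$ & $(j,1)$ & $(i,1)$ & $(j,1)$\\
\bottomrule
\end{tabular}
\end{center}
With these labels, every even edge that is not incident with a grid is monotone.

In the grid of $(x,y)$ at level $j$, give $g_{a,b}$ a \emph{row mark} if $a<\varphi(x)$, or if $a=\varphi(x)$ and $b<\varphi(y)$. Give it a \emph{column mark} if $b>\varphi(y)$, or if $b=\varphi(y)$ and $a>\varphi(x)$. Its label is $j-\frac12$ if it has no mark, $(j,0)$ if it has only a row mark, $(j,1)$ if it has only a column mark, and $j+\frac12$ if it has both. No mark is lost along an edge between remaining grid nodes, so these edges are monotone.

An attaching edge increases the height unless its connector node has height $j$. That happens in four cases. The edge $c_{a-1}\to g_{a,1}$ with $a\le\varphi(x)$ goes from label $(j,0)$ to a node with a row mark. The edge $g_{a,n}\to c_a$ with $a\ge\varphi(x)$ goes from a node without a row mark to label $(j,1)$. The edge $c_b\to g_{n,b}$ with $b\ge\varphi(y)$ goes from label $(j,1)$ to a node with a column mark. The edge $g_{1,b}\to c_{b-1}$ with $b\le\varphi(y)$ goes from a node without a column mark to label $(j,0)$. All four are monotone.

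Odd edges preserve the height, so every closed walk stays at one height. Its even edges then preserve the label, and its odd edges exchange $(j,0)$ and $(j,1)$. Hence the walk is even.
\end{proof}

\subsection{Instances far from satisfiable}

\begin{lemma}\label{lem:no}
If every assignment satisfies at most a $1/M$ fraction of the edges, then every transversal has weight at least $(8M-8)\Delta$.
\end{lemma}

\begin{proof}
Delete a transversal. No walk of even edges from $t_j^\sigma$ to $t_j^{1-\sigma}$ remains, for any $j$ and $\sigma$. Hence every track loses a gate. For $\Con^+_{ij}(x)$, this follows from the walk $t_j^0,c_0,\dots,c_n,w^j_n,t_j^1$, and the other tracks are similar. A track is \emph{clean} if it loses exactly one gate. The index of that gate is its \emph{position}, written $\pos$.

\begin{claim}\label{cl:order}
For tracks of the same variable, each of the inequalities
\[
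\pos\Sel_i\le\pos\Con^+_{ij},\qquad
\pos\Con^+_{ij}\le\pos\Sel_j,\qquad
\pos\Con^+_{ij}\le\pos\Con^+_{jj'}
\]
holds whenever its two tracks are clean. For $-$ connectors, the reverse inequalities hold.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:order}]
Suppose that an inequality fails, and let $a$ be its right-hand side. In the three cases, the following walk of even edges remains:
\[
t_i^0,\dots,w^i_a,c_a,\dots,t_i^1;\qquad
t_j^0,\dots,c_a,w^j_a,\dots,t_j^1;\qquad
t_j^0,\dots,c_a,w^j_a,c'_a,\dots,t_j^1 .
\]
Here $c'_a$ is a node of $\Con^+_{jj'}$. Each walk gives a contradiction. For $-$ connectors, we reverse the indices and exchange $t^0$ with $t^1$.
\end{proof}

Say that level $j$ is \emph{locked} for a variable $x$ and a sign if it has a clean lower connector and a clean upper connector of $x$, both of that sign and with the same position. Let $L_j(x)\in\{0,1,2\}$ be the number of signs for which $j$ is locked for $x$.

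\begin{claim}\label{cl:grid}
At least $\sum_x\deg(x)L_j(x)-\Delta/M$ grid nodes are deleted at level $j$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:grid}]
If $j$ is locked for $x$ and the sign $\pm$, let $\varphi^\pm(x)$ be a position that witnesses this. Define the remaining values of $\varphi^\pm$ arbitrarily. Consider the grid of $(x,y)$. If $j$ is locked for $x$ and $+$, then $t_j^0$ reaches the start of row $\varphi^+(x)$ and the end of this row reaches $t_j^1$, so the row loses a node. Likewise, if $j$ is locked for $y$ and $-$, then column $\varphi^-(y)$ loses a node. One node can serve both only if $(\varphi^+(x),\varphi^-(y))$ is allowed.

Using $\varphi^+$ on one side of the bipartition and $\varphi^-$ on the other gives an assignment, and there are two ways to choose the sides. So the pair is allowed for at most $\Delta/M$ ordered pairs $(x,y)$. Summing over the grids proves the claim.
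\end{proof}

For a variable $x$, the \emph{sampled tracks} are its $M$ selectors at sampled levels and its $2(M-1)$ connectors between consecutive sampled levels. Define the random variable
\[
\kappa(x):=2\cdot(\text{number of gates deleted from the sampled tracks of }x)+\sum_{\alpha=1}^M L_{j_\alpha}(x).
\]
By the choice of the weights and Claim~\ref{cl:grid}, the transversal has weight at least
\[
\sum_x\deg(x)\,\E[\kappa(x)]-\Delta .
\]
It remains to show that $\E[\kappa(x)]\ge8M-7$ for every $x$.

Fix $x$. Call a level $j$ \emph{clean} if $\Sel_j(x)$ is clean, and let $a_j$ be the position of this selector. For a clean level $j$, consider the $2-L_j(x)$ signs for which $j$ is not locked. Let $u_j$ count those for which no clean upper connector of that sign has position $a_j$. Let $d_j$ count the others; for them, no clean lower connector of that sign has position $a_j$. Put $\theta_j:=(u_j-d_j)/2\in[-1,1]$.

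Call two clean sampled levels $i<j$ \emph{successive} if no clean sampled level lies between them. With $[\,\cdot\,]$ denoting an indicator, define
\[
\Psi:=\sum_{i<j\text{ successive}}[a_i=a_j]\,(\theta_i-\theta_j).
\]

\begin{claim}\label{cl:kappa}
For every sample, $\kappa(x)\ge8M-6+\Psi$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:kappa}]
Let $i<j$ be successive, and let $m_{ij}$ be the number of sampled connectors between them that are not clean. If all the $+$ connectors between them are clean, then by Claim~\ref{cl:order} the positions are non-decreasing from $a_i$ through these connectors to $a_j$. If all the $-$ connectors are clean, the positions along them are non-increasing.

Hence $m_{ij}\ge1$ if $a_i\ne a_j$. Suppose that $a_i=a_j$. If all the connectors of one sign are clean, then they all have position $a_i$, and this sign is counted in neither $u_i$ nor $d_j$. So $m_{ij}\ge\max\{u_i,d_j\}$ and $2m_{ij}\ge u_i+d_j$. In both cases,
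\[
2m_{ij}\ge\frac{u_i+d_i}2+\frac{u_j+d_j}2+[a_i=a_j]\,(\theta_i-\theta_j).
\]
Only the first and last clean sampled levels lie in fewer than two successive pairs. Summing gives
\[
2\sum m_{ij}\ \ge\sum_{j\text{ clean, sampled}}(2-L_j(x))-2+\Psi .
\]

Now count the terms of $\kappa(x)$. One deleted gate on each sampled track contributes $6M-4$. Each sampled level that is not clean contributes $2$ more through its selector. By the last inequality, the connectors that are not clean and the terms $L_j(x)$ together contribute at least $2$ for each clean sampled level, plus $\Psi-2$.
\end{proof}

\begin{claim}\label{cl:psi}
$|\E[\Psi]|\le1$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:psi}]
For a word $\omega$, let $j$ be a uniformly random level with prefix $\omega$. Define $\mu_\omega,\nu_\omega\in\mathbb R^n$ by
\[
\mu_\omega(a):=\Pr[\,j\text{ is clean and }a_j=a\,],\qquad
\nu_\omega(a):=\E\big[\theta_j\cdot[\,j\text{ is clean and }a_j=a\,]\big].
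\]
Both vectors have Euclidean norm at most $1$. Given the prefix $\omega$ of the sample, the sampled levels are independent. Therefore
\[
\E[\Psi\mid\omega]=\sum_{\alpha<\beta}\xi_{\alpha\beta}\big(\langle\nu_{\omega\alpha},\mu_{\omega\beta}\rangle-\langle\mu_{\omega\alpha},\nu_{\omega\beta}\rangle\big),
\]
where $\xi_{\alpha\beta}\in[0,1]$ is the conditional probability that no sampled level strictly between $j_\alpha$ and $j_\beta$ is clean. The difference in parentheses equals
\[
\langle\nu_{\omega\alpha},\mu_{\omega\beta}-\mu_{\omega\alpha}\rangle+\langle\mu_{\omega\alpha},\nu_{\omega\alpha}-\nu_{\omega\beta}\rangle .
\]
Its absolute value is at most $\epsilon_\alpha+\epsilon_\beta$, where $\epsilon_\alpha:=\|\mu_{\omega\alpha}-\mu_\omega\|+\|\nu_{\omega\alpha}-\nu_\omega\|$. Hence $|\E[\Psi]|\le M^2\,\E[\epsilon_\alpha]$, with $\alpha$ uniform in $[M]$.

The vector $\mu_\omega$ is the average of the vectors $\mu_{\omega\alpha}$. So
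\[
\E_\alpha\|\mu_{\omega\alpha}-\mu_\omega\|^2=\E_\alpha\|\mu_{\omega\alpha}\|^2-\|\mu_\omega\|^2 .
\]
When we average over $\omega$ and its $q$ possible lengths, the right-hand side telescopes to at most $1/q$. The same holds for $\nu$. By the Cauchy--Schwarz inequality, $\E[\epsilon_\alpha]\le2/\sqrt q=1/M^2$.
\end{proof}

Claims~\ref{cl:kappa} and~\ref{cl:psi} give $\E[\kappa(x)]\ge8M-7$, which proves Lemma~\ref{lem:no}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Choose $M$ so that $(8M-8)/(7M)>8/7-\varepsilon$. The numbers $p_j$ and $p_{ij}$ have a common denominator $Q$ that depends only on $M$. Multiply all weights by $Q$ and let $k:=7M\Delta Q$. Then $k$ is bounded by a function of the number of variables.

Subdivide each even edge once by a protected node, so that the parity of a walk becomes the parity of its length. Replace each node of weight $h$ by $h$ twins, and each protected node by $2k$ twins, joining all twins of $u$ to all twins of $v$ for every edge $uv$. Call the resulting digraph $D$. It is constructed in polynomial time.

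A digraph has an odd cycle if and only if it has an odd closed walk. So a transversal of weight $h$ gives a directed odd cycle transversal of $D$ of size $h$. Conversely, given one of size $h<2k$, the nodes that lose all their twins form a transversal of weight at most $h$. By Lemmas~\ref{lem:yes} and~\ref{lem:no}, the optimum of $D$ is at most $k$ in the satisfiable case, and more than $(8/7-\varepsilon)k$ in the other case. An FPT $(8/7-\varepsilon)$-approximation would therefore contradict Proposition~\ref{prop:pih}.
\end{proof}

\section{Discussion}\label{sec:discussion}

We gave an FPT $8/7$-approximation for \doct\ and showed that the factor is optimal under PIH. The two bounds are tight in the same proportions. In the reduction, connectors, selectors and grids carry weight in the ratio $4:2:1$ as $M$ grows. In the algorithm, the three bounds coincide when $c=4k/7$, $b-s=2k/7$ and $s=k/7$.

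Three questions remain. Firstly, our dependence on $k$ is computable but very large, because Proposition~\ref{prop:csp} relies on model checking for structures of bounded twin-width. Can a factor below $2$ be achieved in time $2^{O(k)}n^{O(1)}$?

Secondly, the $2$-approximation of \cite{LRSZ20} extends to edges labeled by permutations. Our second sweep uses the fact that an edge has only two copies. What is the best factor for larger label sets?

Finally, the number of levels in our reduction grows as $\varepsilon$ tends to zero. It would be interesting to determine the best factor for ordered instances with a fixed number of terminals.

\appendix
\section{Proofs of the standard tools}

The \emph{reach} of a $v\to T$ edge cut is the set of nodes reachable from $v$ after its deletion. A minimal cut is \emph{important} if no cut of at most the same size has a strictly larger reach. There are at most $4^h$ important cuts of size at most $h$, and they can be listed in FPT time. For every cut, there is an important cut that is no larger and whose reach contains that of the given cut \cite[Ch.~8]{book}.

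\begin{proof}[Proof of Proposition~\ref{prop:shadow}]
For an edge set $E'$, let $Z(E')$ be the set of nodes $v\notin T$ such that $E'$ contains an important $v\to T$ cut of size at most $k$.

Let $v\in W$, and let $Y$ be the set of nodes reachable from $v$ inside $W$. Then $\delta(Y)\subseteq\delta(W)$, and we claim that $\delta(Y)$ is important. Otherwise some cut has a reach $Y'\supsetneq Y$ with $|\delta(Y')|\le|\delta(Y)|$. The set $Y'$ contains the head of an edge of $\delta(Y)$, so $Y'\not\subseteq W$. Also $\delta(Y)\subseteq\delta(W\cap Y')$. Submodularity now gives $|\delta(W\cup Y')|\le|\delta(W)|$, although $W$ is closed. Hence $W\subseteq Z(E')$ whenever $\delta(W)\subseteq E'$.

By \eqref{eq:absorb}, each $v\in Q\setminus T$ reaches $T$ in $H-\delta(W)$. So each important $v\to T$ cut of size at most $k$ has an edge outside $\delta(W)$. Choose one such edge from each of these at most $k4^k$ cuts. If $E'$ avoids the chosen edges, then $Z(E')\cap Q=\emptyset$. A universal family \cite{NSS95} of $f(k)\log n$ edge sets realizes every subset of any $k+k4^k$ edges. One of its members contains $\delta(W)$ and avoids the chosen edges.
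\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:anti}]
Add a node $t$ and the edges $v_it$. For each $i$, the edges leaving $Y_i$ now form a $z\to t$ cut of size at most $h+1$ whose reach contains $v_i$. So some important cut of size at most $h+1$ has $v_i$ in its reach, and it must contain the edge $v_it$. All such cuts together have at most $(h+1)4^{h+1}$ edges.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ordered}]
The FPT $2$-approximation of \cite{LRSZ20} gives a directed odd cycle transversal $S_0$ of $D$ with $|S_0|\le2k$. To build $G$, replace each node $v$ by an even edge $v^-v^+$, and each edge $uv$ by $2k+1$ parallel odd edges $u^+v^-$. Let $S$ consist of the edges $v^-v^+$ for the nodes $v$ of a solution. Then $G-S$ has no odd closed walk.

We guess how the strong components of $G-S$ partition $\{v^+:v\in S_0\}$, and a topological order of the parts. Let $t_j$ be any member of the $j$th part. For each other member $v^+$ of that part, all walks from $t_j$ to $v^+$ and from $v^+$ to $t_j$ in $G-S$ have the same parity. We guess it, and add $2k+1$ parallel edges of this parity in each direction between the two nodes. Each new edge can be replaced by a walk of the same parity in $G-S$, and each node $v^-$ still has out-degree one. Hence $S$ is ordered.

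Let $S'$ be feasible with $|S'|\le2k$. It misses an edge of every bundle of parallel edges. Suppose that an odd cycle of $D$ avoids $\{v:v^-v^+\in S'\}$. The cycle contains some $v\in S_0$, so it gives an odd closed walk through $v^+$ in $G-S'$. If $v^+$ is not a terminal, we insert a detour to its terminal and back, which does not change the parity. This contradicts the feasibility of $S'$.
\end{proof}

\end{document}
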